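\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\def\ZZ{\mathbf{Z}}
\def\QQ{\mathbf{Q}}
\def\RR{\mathbf{R}}
\def\TT{\mathbf{T}}
\def\OO{\mathcal{O}}
\def\CD{\mathcal{D}}
\def\CM{\mathcal{M}}
\def\CX{\mathcal{X}}
\def\hh{\mathfrak{h}}
\def\pt{\mathrm{pt}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\disc}{disc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Heights of Rational Points on Twists of Shimura Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a set of discriminants $D$ of density one, we prove that every point of degree at most $(\log D)^{1/3}$ on the Shimura curve $X^D$ has Faltings height at most $D^5$. The bound is unconditional and effective, and it does not involve the field of definition. It applies to the rational points of $X^D/w_D$ and of all Atkin-Lehner twists of all the curves $X^D_0(N)$.
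\end{abstract}

\maketitle

Let $X^D_{/\QQ}$ be the Shimura curve of discriminant $D>1$, and let $C^D(N,d,m)$ be the twist of its cover $X^D_0(N)$ by $\QQ(\sqrt d)$ and $w_m$. Stankewicz \cite{St14} gave criteria for these twists to have local points. Behind those criteria lies a global question: which twists have rational points, and what are they? Such points give quadratic points of $X^D$, and Coleman's conjecture on endomorphism rings predicts that for large $D$ they all have complex multiplication.

The difficult case is that of the full involution. The curve $X^D/w_D$ has points everywhere locally \cite{Cl03}, and every factor of its Jacobian has odd analytic rank. Methods which need a quotient of rank zero therefore leave this case aside. That is so for the work of Parent and Yafaev \cite{PY} on Shimura curves, and for Parent's conditional height bound \cite{Pa} on quadratic points of $X_0(p)$. Clark and Stankewicz \cite{CS} found infinitely many twists violating the Hasse principle by applying Faltings' theorem to $X^D/w_D$, an argument which gives no bound on the twists that do have points.

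In this paper we bound the heights of all points of small degree, the full involution included. Write $h_F(P)$ for the stable Faltings height of the abelian surface attached to $P\in X^D(\overline\QQ)$, and $\omega(D)$ for the number of primes dividing $D$.

\begin{theorem*}[\ref{Main}]
There are effective absolute constants $c>0$ and $D_*$ with the following property. Let $D\ge D_*$ have at least two prime factors which are $1\bmod 12$. Let $K$ be an imaginary quadratic field of discriminant $\Delta$ and class number $h$, with $|\Delta|\le D^{1/100}$ and every $p\mid D$ inert in $K$. If $P\in X^D(\overline\QQ)$ and
$$[\QQ(P):\QQ]\le c\min\left(\log D,\ 2^{\omega(D)}/h\right),$$
then $h_F(P)\le D^5$.
\end{theorem*}

A suitable field $K$ almost always exists, and we obtain the following.

\begin{corollary*}[\ref{DensityOne}]
There is a set $\CD$ of density one among the discriminants such that for $D\in\CD$:
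\begin{itemize}
\item every point $P\in X^D(\overline\QQ)$ of degree at most $(\log D)^{1/3}$ has $h_F(P)\le D^5$;
\item if an abelian surface over a number field of degree at most $(\log D)^{1/3}$ has as its geometric endomorphism algebra the quaternion algebra of discriminant $D$, then its stable Faltings height is at most $2D^5$.
\end{itemize}
\end{corollary*}

\begin{corollary*}[\ref{Twists}]
If $D\in\CD$ and $C^D(N,d,m)(\QQ)\neq\emptyset$, then $\log|d|\ll D^5$ and $N\le D^{O(1)}$.
\end{corollary*}

Thus for $D\in\CD$ a single finite search accounts for the rational points on all twists at all levels. Every everywhere locally soluble twist outside the stated range violates the Hasse principle. We do not prove that non-CM points of small degree are absent. A preprint of Stankewicz \cite{St15} asserts that $(X^D/w_D)(\QQ)$ is empty for a family of $D$ of density zero, and we make no use of it.

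Effective forms of Vojta's conjecture in bounded degree were announced this month by Alp\"oge (see \cite[\S1.4]{Tu}) and by OpenAI \cite{OAI}. They would give a computable bound for each fixed curve and degree. Moreover \c Turca\c s \cite{Tu} deduces Serre's uniformity from the Bombieri-Lang conjecture, by an argument which one may expect to adapt to Shimura curves in each fixed degree. Nothing below depends on these works. We know of no result, in them or elsewhere, which bounds the heights of all points of $X^D$ up to a degree growing like a power of $\log D$.

The idea of the proof is this. Vojta's inequality \cite{Vo91} forbids two large points of very different heights from pointing in the same direction in the Jacobian. It is ineffective because the smaller point is not known. We take the smaller point to be a CM point $Q$. By Gross-Zagier and Kolyvagin, the trace of $Q$ spans every Hecke eigenspace of the Mordell-Weil group in which it is nonzero. A Hecke operator with real coefficients therefore turns $Q$ toward any given large point $P$. The height of $Q$ is too small for the usual argument, but the pair $(P,Q)$ has $2^{\omega(D)}$ Atkin-Lehner translates, and using them all at once makes up the deficit.

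The use of a known point as an ``anchor'', and of a group action to strengthen it, comes from Bombieri's Thue-Siegel principle \cite{Bo82,Bo93}. Running Vojta's method on the arithmetic Siu inequality is due to Yuan \cite{Yu25}; see also \cite{YYZ}. Garcia-Fritz and Pasten \cite{GP} obtain effective bounds from automorphisms through Mumford's inequality. They need many automorphisms relative to the rank, whereas we have only $D^{o(1)}$ of them and the rank is expected to be comparable to the genus.

The first two sections supply the field $K$ and the geometry of $X^D$. The third estimates heights of CM points, and the fourth converts one of these estimates into bounds for intersection numbers. The fifth studies small sections on $X^D\times X^D$, and the last proves the results above. Implied constants are effective, and absolute apart from a dependence on $\varepsilon$ in analytic estimates. From Section 2 on, $D$ exceeds an effective absolute constant.

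\section{Quaternion Arithmetic}

\subsection{Basic definitions}

A \emph{discriminant} is a product $D>1$ of an even number of distinct primes. Discriminants have positive density in the integers. Let $B_D$ be the quaternion algebra over $\QQ$ of discriminant $D$, and $\OO$ a maximal order in it.

\begin{definition}
A discriminant $D$ is \emph{admissible} if at least two of its prime factors are $1\bmod 12$. An \emph{inert field} for $D$ is an imaginary quadratic field in which every $p\mid D$ is inert.
\end{definition}

Almost all discriminants are admissible. An inert field embeds into $B_D$, and if $D$ is admissible its only units are $\pm1$.

\subsection{Small inert fields}

\begin{theorem}\label{SmallField}
Fix $\varepsilon>0$. All but $o(x)$ discriminants $D\le x$ have an inert field with $|\Delta|\le(\log x)^{\log 2+\varepsilon}$.
\end{theorem}

\begin{proof}
Let $\CM$ be a set of squarefree integers $m\le U$ with $m\equiv1\bmod 8$. For $t\ge U^{20}$ we have
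\begin{equation}\label{meanvalue}
\sum_{p\le t}\Big|\sum_{m\in\CM}\Big(\frac mp\Big)\Big|^2\ll \#\CM\,\frac t{\log t}.
\end{equation}
To see this, bound the primes $p\le t^{1/4}$ trivially, majorize the others by Selberg's sieve weights of level $t^{1/2}$, and expand the square. The diagonal gives the right side. Each of the at most $U^2$ other terms involves a nonprincipal character of modulus at most $U^2$, and is $O(U^2t^{0.51})$.

Put $\ell=\log\log x$, $U_1=\ell^{10}$ and $U_2=(\log x)^{\log2+\varepsilon/2}$. Fix $0<\delta<1/3$ with $((1-\delta)/2)^{(1+\delta)\ell}\ge(\log x)^{-\log 2-\varepsilon/4}$. Write $D=D_0D_1D_2$, where the prime factors of the three parts lie in $[2,U_1^{20}]$, $(U_1^{20},U_2^{20}]$ and $(U_2^{20},\infty)$. By the inequalities of Markov and Tur\'an-Kubilius, we may assume
$$\log D_0\le(\log\ell)^2,\qquad\omega(D_0D_1)\le2\log\ell,\qquad\omega(D)\le(1+\delta)\ell.$$
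Let $d_0\le 8D_0$ be the least positive integer such that $d_0\equiv3\bmod8$ and $\left(\frac{-d_0}p\right)=-1$ for all odd $p\mid D_0$.

For $i=1,2$ we construct $d_i$ from $d_{i-1}$. Take the primes up to $\sqrt{U_i}$ not dividing $2D_0\cdots D_{i-1}$. Sort them by their residues modulo $8$ and their Legendre symbols modulo the odd primes of $D_0\cdots D_{i-1}$. Let $\CM$ consist of the products of two distinct primes from a largest class, so that $\#\CM\ge U_i\ell^{-5}$. Now go through the primes $p\mid D_i$ in increasing order, each time keeping only those $m\in\CM$ with $\left(\frac{-d_{i-1}m}p\right)=-1$. Call $p$ \emph{bad} if the proportion kept is less than $(1-\delta)/2$. Until a bad prime occurs, our assumptions give $\#\CM\ge\ell^2$. If none occurs, let $d_i=d_{i-1}m$ for the least remaining $m$. Then $\QQ(\sqrt{-d_2})$ is an inert field, and $d_2\le8D_0U_1U_2$ is small enough.

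It remains to count those $D$ for which a first bad prime $p$ occurs. Write $D=apb$, where $a$ is the product of the prime factors less than $p$. For each $i$, the current set $\CM$ is determined by $a$. A bad prime either divides $d_{i-1}$ or has $|\sum_{m\in\CM}(\frac mp)|>\delta\,\#\CM$. So by \eqref{meanvalue}, for given $a$ there are $O(\ell^{-2}t/\log t)$ possible bad primes up to any $t\ge2$. The sieve bounds the number of $b>1$ by $O(x/(ap\log p))$. If $P^+(a)$ is the largest prime factor of $a$, with $P^+(1)=1$, the total count is therefore
$$\ll\frac x{\ell^2}\sum_{a\le x/2}\frac1a\left(\frac1{\log(x/a)}+\frac1{\log 2P^+(a)}\right)\ll\frac x\ell.\qedhere$$
\end{proof}

\section{Shimura Curves}

From now on $D$ is admissible and $X=X^D$. Let $J$ be its Jacobian and $W$ its Atkin-Lehner group, of order $2^{\omega(D)}$.

In any characteristic, the $\OO$-linear endomorphisms of an abelian $\OO$-surface embed into $B_D\otimes\QQ_p$ for each $p\mid D$ other than the characteristic. By admissibility, the only automorphisms are $\pm1$. Hence $X$ has no elliptic points, its genus is $g=1+\varphi(D)/12$, and Drinfeld's model $\CX_{/\ZZ}$ \cite{Dr} is regular and stable. Hyperbolic units of $\OO$ have integral trace, so the injectivity radius of $X(\mathbf C)$ has an absolute lower bound.

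\begin{definition}
Let $\overline\Omega$ be the dualizing sheaf of $\CX$ with the hyperbolic metric, and let $\hh$ be the associated absolute height. Put $\overline\xi=\overline\Omega/(2g-2)$, and let $\xi$ be its class on $X$.
\end{definition}

Yuan's computation of the Kodaira-Spencer map \cite[Theorem 1.1]{Yu22} gives
\begin{equation}\label{KS}
\hh(x)=h_F(x)+\tfrac12\log D+O(1).
\end{equation}
Faltings heights of surfaces are bounded below. Thus $\hh(x)\ge\frac12\log D-O(1)$, and $\overline\xi$ is nef.

\subsection{Hecke operators and heights}

The letter $f$ will range over the $g$ newforms of weight two on $\Gamma_0(D)$. Their coefficients are $a_f(n)=\sqrt n\,\lambda_f(n)$. By Ribet \cite{Ri75,Ri80}, $J$ is isogenous to $J_0(D)^{\mathrm{new}}$, and $\End(J_{\overline\QQ})\otimes\QQ$ is the Hecke algebra $\TT$. So an element $T\in\TT\otimes\RR$ is an arbitrary tuple of real eigenvalues $T_f$, and we put $\|T\|^2=\sum T_f^2$. For $q\mid D$, the involution $w_q$ has eigenvalues $a_f(q)=\pm1$.

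Give $J(\overline\QQ)\otimes\RR$ the N\'eron-Tate pairing $\langle\ ,\ \rangle$ of the Poincar\'e bundle, with norm $|\cdot|$. It is the orthogonal sum of its $f$-eigenspaces, and a subscript $f$ denotes projection. Inside pairings and norms, a point $x\in X(\overline\QQ)$ stands for $x-\xi$.

For $T\in\TT\otimes\RR$, the form $\langle a,Ta\rangle$ is the height of a canonically metrized symmetric $\RR$-line bundle on $J$ \cite{Zh}. Let $\theta_T$ be its pullback to $X$. It has degree $2\sum T_f$, and it is nef if all $T_f\ge0$. We write $\theta_f$ when $T$ is the idempotent of $f$, and $\theta=\sum\theta_f$. By adjunction, the class underlying $\theta$ is $2g\xi$.

\subsection{Correspondences of small degree}

Let $C\subset(X\times X)_{\overline\QQ}$ be an irreducible curve which is not a fiber. Let $c_1,c_2$ be the degrees of its two projections, and $C_f$ the eigenvalues of the endomorphism it induces on $J$. We have $C^2=2c_1c_2-2\sum C_f^2$, so adjunction gives
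\begin{equation}\label{adj}
\sum_fC_f^2\le c_1c_2+g(c_1+c_2).
\end{equation}
We call $C$ \emph{modular} if it comes from an element of $B_D^\times$ of positive norm. It is then the composite of some $w_q$ with the cyclic Hecke correspondence of some index $m$ prime to $D$. In that case
\begin{equation}\label{modular}
c_1=c_2\ge m,\qquad C_f=a_f(q)\sum_{e^2\mid m}\mu(e)a_f(m/e^2).
\end{equation}

The first step of the next proof follows the treatment of automorphisms by Kenku and Momose \cite{KM}.

\begin{lemma}\label{SmallCorr}
If $c_1+c_2\le D^{3/4}$, then $C$ is modular.
\end{lemma}

\begin{proof}
Choose a prime $\ell\nmid D$ with $\ell\ll\log D$. Since $\TT$ is commutative, for any two points $x,x'$ the effective divisors $CT_\ell x+T_\ell Cx'$ and $T_\ell Cx+CT_\ell x'$ are linearly equivalent. Their degree is $2(\ell+1)c_1$, while the gonality of $X$ is at least $\frac{21}{200}(g-1)$ \cite{Ab}. So they are equal, and the divisor $CT_\ell x-T_\ell Cx$ does not depend on $x$. For general $x$ it avoids any given finite set, so it is zero.

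Let $S$ be the finite set of points at which the multivalued map $x\mapsto Cx$ is branched. As $T_\ell$ is \'etale and symmetric, $T_\ell C$ is branched exactly on $S$ and $CT_\ell$ exactly on $T_\ell S$. Thus $T_\ell S=S$. Orbits of $T_\ell$ are infinite, so $S$ is empty. The same applies to the transpose of $C$, and hence the normalization of $C$ is \'etale over both factors. It therefore comes from an automorphism of the upper half plane commensurating $\OO^1$, that is, from an element of $B_D^\times$.
\end{proof}

\section{Heights of CM Points}

Let $K$ be an inert field, with discriminant $\Delta$, character $\eta$, class number $h$ and Hilbert class field $H$. The points of $X$ with CM by the maximal order of $K$ are defined over $H$, and $W\times\Gal(H/K)$ permutes them simply transitively \cite[\S5]{GoRo}. Let $Q$ be one of them. Its surface is a product of two elliptic curves with CM by that order. So \eqref{KS} and the Chowla-Selberg formula give
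\begin{equation}\label{CS}
\hh(Q)=\tfrac12\log(D|\Delta|)+\frac{L'}L(1,\eta)+O(1).
\end{equation}
We center $L$-functions at $1/2$, and a superscript $(D)$ removes the Euler factors at $D$. Let $(f,f)$ be the integral of $|f|^2dx\,dy$ over $X_0(D)$. For a character $\chi$ of $\Gal(H/K)$, put $y_\chi=\sum_\sigma\chi(\sigma)(Q^\sigma-\xi)$. The Rankin-Selberg function $L(s,f,\chi)$ has conductor $(D\Delta)^2$ and sign $-1$.

\begin{theorem}\label{GZK}
\begin{enumerate}
\item \cite[Theorem 1.5]{CST} There is an absolute constant $\kappa>0$ such that
$$|y_{\chi,f}|^2=\kappa\sqrt{|\Delta|}\,L'(\tfrac12,f,\chi)/(f,f).$$
\item \cite{GZ,KL} If $L'(\frac12,f,1)\ne0$, the $f$-eigenspace of $J(K)\otimes\RR$ has dimension one.
\end{enumerate}
\end{theorem}

Put $Z_f(s)=\sum\lambda_f(n^2)n^{-s}=L(s,\mathrm{Sym}^2f)/\zeta^{(D)}(2s)$. By \cite[Lemma 2.5]{ILS} and the zero-free region in the appendix to \cite{HL},
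\begin{equation}\label{sym}
(f,f)\asymp DZ_f(1),\qquad Z_f(1)\gg1/\log D,\qquad (Z_f'/Z_f)(1)\ll\log D.
\end{equation}
The other standard analytic tools used below are in \cite{IK}.

\subsection{Fields of large discriminant}

The next calculation is modeled on one of Ricotta and Templier \cite{RT}.

\begin{lemma}\label{LargeCM}
For each $f$ there is a point $Q\in X(\overline\QQ)$ of degree at least $g$ with $\hh(Q)\ll\log D$ and $|Q_f|^2\ll(\log D)/g$.
\end{lemma}

\begin{proof}
Let $U=D^A$ for a large absolute constant $A$. Fix a class modulo $8D$ in which $d\equiv3\bmod 8$ and $-d$ is a nonresidue modulo each odd $p\mid D$. It contains $\gg U/D$ squarefree $d\in[U,2U]$, each giving an inert field with $\Delta=-d$. By the Landau-Page theorem, after discarding at most one $d$ we have $L(1,\eta)\gg1/\log U$ and $(L'/L)(1,\eta)\ll\log U$. Then $h\ge g$, and $\hh(Q)\ll\log D$ by \eqref{CS}.

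Parseval's identity gives $|Q_f|^2=h^{-2}\sum_\chi|y_{\chi,f}|^2$. Apply Theorem \ref{GZK}(1) and the approximate functional equation. The sum over $\chi$ retains only principal ideals, so
$$|Q_f|^2=\frac{\kappa\sqrt d}{h\,(f,f)}\sum_{(k,D)=1}\frac{\eta(k)}k\sum_{a,b}\frac{\lambda_f(n)}{\sqrt n}V\Big(\frac{k^2n}q\Big),\qquad V(t)=\frac1{2\pi i}\int_{(2)}\Gamma(1+z)^2t^{-z}\frac{dz}{z^2}.$$
Here $q=Dd/4\pi^2$ and $n=(a^2+db^2)/4$, where $(a,b)\ne(0,0)$ runs over integers of equal parity. Write the double sum as $S_0(d)+S_1(d)$, according to whether $b=0$ or not. Then
$$S_0(d)=\frac1{\pi i}\int_{(2)}L^{(D)}(1+2z,\eta)Z_f(1+2z)\,q^z\,\Gamma(1+z)^2\frac{dz}{z^2}.$$
Move the contour to $\Re z=-1/8$. By Burgess' bound the new integral is $O(D^{O(1)}U^{-1/33})$. By \eqref{sym} the residue is $O(L^{(D)}(1,\eta)Z_f(1)\log D)$.

We bound $S_1(d)$ on average. Up to a negligible error, $k,|b|\le DU^\varepsilon$ and $|a|\le DU^{1/2+\varepsilon}$. Also $n\ge U/4$, so trivially $S_1(d)\ll D^{O(1)}U^{O(\varepsilon)}$. Detect squarefree $d$ by $\sum_{e^2\mid d}\mu(e)$, reading $\eta(k)$ as a Kronecker symbol. The terms with $e>U^{1/10}$, and the discarded $d$, contribute $D^{O(1)}U^{9/10+O(\varepsilon)}$ in all.

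For smaller $e$, fix $k,a,b$ and the class of $d$ modulo $8k$. Then $\eta(k)$ is constant and $n$ runs through an arithmetic progression. Wilton's bound
$$\sum_{n\le t}\lambda_f(n)e^{2\pi in\vartheta}\ll D^{O(1)}t^{1/2}\log 2t\qquad(\vartheta\in\RR)$$
and partial summation show that the sum over $d$ is $\ll D^{O(1)}U^{O(\varepsilon)}$. Summing over the remaining variables gives $\sum_dS_1(d)\ll D^{O(1)}U^{9/10+O(\varepsilon)}$. If $A$ is large, some $d$ therefore has $S_1(d)\le U^{-1/20}$. For this $d$, the class number formula and \eqref{sym} give
$$|Q_f|^2\ll\frac{\log D}D\prod_{p\mid D}\Big(1+\frac1p\Big)\ll\frac{\log D}g.\qedhere$$
\end{proof}

\subsection{Fields of small discriminant}

Now suppose $|\Delta|\le D^{1/100}$, and put $y=\frac12(1+w_D)y_1\in J(K)\otimes\QQ$.

\begin{theorem}\label{SmallCM}
We have $|y|^2\gg h\,\hh(Q)$. Define $Y\in\TT\otimes\RR$ by $Y_f=|y_f|^2/|y|^2$. Then every irreducible curve $C\subset(X\times X)_{\overline\QQ}$ which is not a fiber satisfies
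$$\sum_fY_fC_f\ge-O\Big(\frac{c_1+c_2}{\log D}\Big).$$
\end{theorem}

\begin{proof}
Let $r(m)=\sum_{e\mid m}\eta(e)$. We first show that for $q\mid D$ with $q<\sqrt D$, and $m\le D^{1/100}$ prime to $D$,
\begin{equation}\label{moment}
\sum_fa_f(mq)|y_f|^2=\delta_{q=1}\,r(m)\Lambda+O(h\,\tau(m)\log2m),
\end{equation}
where $\Lambda\asymp h\,\hh(Q)$ does not depend on $m$.

Put $N_1=\sqrt D/2\pi$ and $N_\pm=D^{1/2\pm1/12}|\Delta|/2\pi$, and define
$$A_f=\frac1{\pi i}\int_{(2)}L(\tfrac12+z,f)N_1^z\,\Gamma(1+z)\frac{dz}{z^2},\qquad B_f^\pm=\frac1{2\pi i}\int_{(2)}L(\tfrac12+z,f\otimes\eta)N_\pm^z\,\Gamma(1+z)\frac{dz}z.$$
The signs of $f$ and $f\otimes\eta$ are $-a_f(D)$ and $a_f(D)$. Hence $B_f^++a_f(D)B_f^-=L(\frac12,f\otimes\eta)$, which vanishes if $a_f(D)=-1$. If $a_f(D)=1$, then $A_f=L'(\frac12,f)$. So for every $f$,
$$|y_f|^2=\kappa\sqrt{|\Delta|}\,A_f\big(B_f^++a_f(D)B_f^-\big)/(f,f).$$

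For $q'\mid D$ and $(n,D)=1$, the Petersson formula for newforms \cite[Corollary 2.10]{ILS} reads
$$\frac1{c_D}\sum_f\frac{\lambda_f(n)a_f(q')}{(f,f)}=\delta_{nq'=1}+O\big((nq')^{1/4+\varepsilon}D^{-1+\varepsilon}\big),\qquad c_D\asymp\frac{\varphi(D)}D.$$
Its main term is the expectation $\mathbf E$ in the following model: the $\lambda(\ell)$ for $\ell\nmid D$ have the Sato-Tate law, the $a(p)$ for $p\mid D$ are uniform signs, and all are independent. Expand $a_f(mq')A_fB_f^\pm$ by the Hecke relations, taking $q'=q$ for the sign $+$ and $q'=D/q$ for the sign $-$. In both cases the errors total
$$\ll m^{3/4}q'^{1/4}(N_1N_\pm)^{3/4}D^{-1+\varepsilon}\ll(m|\Delta|)^{3/4}D^{-1/16+\varepsilon}.$$
The main term is
$$\frac2{(2\pi i)^2}\iint L^{(D)}(1+z_1+z_2,\eta)\,G_{q'}(z_1,z_2)\sum_{m_1m_2=m}\frac{\eta(m_2)}{m_1^{z_1}m_2^{z_2}}\,N_1^{z_1}N_\pm^{z_2}\,\Gamma(1+z_1)\Gamma(1+z_2)\frac{dz_1\,dz_2}{z_1^2z_2},$$
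where
$$G_{q'}(z_1,z_2)=\mathbf E\Big[a(q')\prod_{p\mid D}\big(1-a(p)p^{-1-z_1}\big)^{-1}\big(1+a(p)p^{-1-z_2}\big)^{-1}\Big].$$
Move $z_2$ and then $z_1$ to real part $-1/4$. This leaves the residue at the origin, with an error $O(D^{-1/16})$.

At the origin the product over $p\mid D$ equals $G=\prod(1-p^{-2})^{-1}$, whatever the signs are. Its logarithmic derivative in $z_1$ there is $-\sum_{p\mid D}(a(p)p+1)(\log p)/(p^2-1)$. Hence $G_{q'}(0,0)=\delta_{q'=1}G$ and $\partial_1G_{q'}(0,0)\ll1$. This proves \eqref{moment} with
$$\Lambda=2\kappa\,c_D\,G\sqrt{|\Delta|}\,L^{(D)}(1,\eta)\Big(\tfrac12\log D+\frac{L^{(D)\prime}}{L^{(D)}}(1,\eta)\Big).$$
The factor before the parenthesis is $\asymp h$. By \eqref{CS}, the parenthesis is $\hh(Q)-\frac12\log|\Delta|+O(\log\log D)\asymp\hh(Q)$. Taking $m=q=1$ gives $|y|^2\asymp h\,\hh(Q)\gg h\log D$.

Suppose $C$ is modular, as in \eqref{modular}. As $Y_f=0$ unless $a_f(D)=1$, we may assume $q<\sqrt D$. If $m>D^{1/100}$, the claim follows from $C_f\ll m^{2/3}$ and $\sum Y_f=1$. Otherwise apply \eqref{moment}. The sum $\sum_{e^2\mid m}\mu(e)r(m/e^2)$ counts primitive ideals of norm $m$, so the main term is nonnegative. Thus $\sum Y_fC_f\ge-O(m/\log D)$.

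If $C$ is not modular, then $c_1+c_2>D^{3/4}$ by Lemma \ref{SmallCorr}. So \eqref{adj} gives $\sum C_f^2\ll D^{1/4}(c_1+c_2)^2$. The convexity bound and \eqref{sym} give $\sum Y_f^2\le\max Y_f\ll|\Delta|D^{-1/2+\varepsilon}\ll D^{-2/5}$. The Cauchy-Schwarz inequality finishes the proof.
\end{proof}

\section{Intersection Numbers on $X^D$}

We now show that the height of any large point is shared almost equally among the newforms.

\begin{theorem}\label{Flat}
For all $f,f'$ and all $x\in X(\overline\QQ)$ the following hold.
\begin{enumerate}
\item $0\le\theta_f\cdot\theta_{f'}\ll(\log D)/g$.
\item $|x_f|^2=\hh(x)/(g-1)+O\big(\sqrt{\hh(x)(\log D)/g}\,\big)$.
\item If $x$ has degree $n\le g$, then $\log|\disc\QQ(x)|\ll n\,\hh(x)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x$ have degree $n$. At each of its conjugates, uniformize $X(\mathbf C)$ by the unit disc with a coordinate $t$ centered there. Give the closure of $x$ in $\CX$ the Green function $\sum\log^+(1/|Dt|)$, summed over the conjugates. Let $\overline x$ be this arithmetic divisor divided by $n$. The archimedean terms between distinct conjugates are nonnegative, so adjunction gives
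\begin{equation}\label{selfint}
\overline x^2\ge\frac{\log|\disc\QQ(x)|}{n^2}-\frac{\hh(x)+2\log D}n.
\end{equation}
Let $M$ be $\overline\xi$ or $\theta_f/2$. It is nef of degree one. Its curvature is at most a constant times the hyperbolic form; for $\theta_f$ this is the mean value inequality for a holomorphic differential of norm one. Hence $M\cdot\overline x$ is the $M$-height of $x$ up to $O(D^{-2})$.

By the arithmetic Hodge index theorem \cite{YZ}, the negative of the intersection form is positive semidefinite in degree zero. So $\rho(M,M')=\sqrt{-(M-M')^2}$ satisfies the triangle inequality on classes of degree one. For the point $Q$ of Lemma \ref{LargeCM} and either choice of $M$, \eqref{selfint} gives
$$M^2+\rho(M,\overline Q)^2=2M\cdot\overline Q-\overline Q^2\le O((\log D)/g).$$
Both terms on the left are nonnegative. So $\overline\xi^2$, $\theta_f^2$ and $\rho(\theta_f/2,\overline\xi)^2$ are all $O((\log D)/g)$. Part (1) follows from $2M\cdot M'=M^2+M'^2+\rho(M,M')^2$.

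For any $x$, \eqref{selfint} gives $\rho(\overline x,\overline\xi)^2=2\overline\xi\cdot\overline x-\overline\xi^2-\overline x^2\ll\hh(x)$. Moreover
$$(\theta_f/2-\overline\xi)\cdot\overline x=(\theta_f/2-\overline\xi)\cdot(\overline x-\overline\xi)+O((\log D)/g),$$
and the Cauchy-Schwarz inequality gives (2). Finally $\rho(\overline x,\overline\xi)^2\ge0$ gives $\overline x^2\le2\overline\xi\cdot\overline x$, which with \eqref{selfint} is (3).
\end{proof}

\section{Small Sections on $X^D\times X^D$}

For $u,v>0$ and $T\in\TT\otimes\RR$, let $\overline L=\overline L(u,v,T)$ be the canonically metrized bundle on $X\times X$, pulled back from $J\times J$, with height
$$h_L(x,x')=u|x|^2-2\langle x,Tx'\rangle+v|x'|^2.$$
The underlying class $L$ has degree $2gu$ on $X\times\pt$ and $2gv$ on $\pt\times X$, and
\begin{equation}\label{geom}
L^2=8(g^2uv-\|T\|^2),\qquad L\cdot C=2g(uc_1+vc_2)-4\sum_fT_fC_f.
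\end{equation}
In this section $u,v,T$ are rational, $\|T\|\le1$, and $k$ is a large and sufficiently divisible integer. Let $\Gamma_k$ be the lattice of sections of $kL$ with norm at most one at all finite places. Give it the supremum norm at infinity. Let $\chi_k$ be the logarithm of the ratio of the volume of the unit ball to the covolume of $\Gamma_k$.

\subsection{Existence of small sections}

\begin{lemma}\label{Siu}
We have $-\chi_k\le O\big(k^3(u+v+v^{-1}+\sqrt g)\log D\big)$.
\end{lemma}

\begin{proof}
Write $\overline L=H+\Pi$, where $H=u\,p_1^*\theta+v\,p_2^*\theta$ and $\Pi$ has height $-2\langle x,Tx'\rangle$. For an integrable bundle $M$ on $X$ we have
\begin{equation}\label{Deligne}
(p_i^*M)^2\cdot\Pi=0,\qquad p_1^*\theta\cdot p_2^*M\cdot\Pi=0,\qquad p_i^*M\cdot\Pi^2=-4M\cdot\theta_{T^2}.
\end{equation}
The first holds because $\Pi$ has degree zero on the fibers. The others, for $i=2$, are the intersections of $M$ with two Deligne pairings along $p_2$. These pairings are pulled back from $J$, where $[2]^*$ multiplies them by $2$ and by $4$. They are thus canonically metrized, and are determined by their heights. By the Faltings-Hriljac formula, the heights at $x'$ are $-2\langle\theta-2g\xi,Tx'\rangle=0$ and $-4|Tx'|^2$. The case $i=1$ is symmetric.

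Theorem \ref{Flat}(1) and $\|T\|\le1$ give
$$\theta^2\ll g\log D,\qquad\theta\cdot\theta_{T^2}\ll\log D,\qquad\theta_{T^2}^2\ll(\log D)/g.$$
Put $H'=g^{-1/2}p_1^*\theta+g^{1/2}p_2^*\theta_{T^2}$. Then $H'+\Pi$ is nef, since it comes from the semidefinite form $|g^{-1/4}x-g^{1/4}Tx'|^2$. Expanding $(H'+\Pi)^3\ge0$ by \eqref{Deligne} yields $-\Pi^3\le H'^3\ll\sqrt g\log D$. As $H^3\ge0$, we obtain
$$-\overline L^3\le O\big((u+v+\sqrt g)\log D\big).$$

Now put $B=v^{-1}p_1^*\theta_{T^2}$ and $A=\overline L+B$. Both are nef, since $A$ comes from the form $u|x|^2+|Tx-vx'|^2/v$. Yuan's inequality \cite[Theorem 2.2]{Yu08} states that
$$\chi_k\ge(A^3-3A^2B)k^3/6+o(k^3).$$
It is proved for ample hermitian bundles. It extends to nef adelic ones by adding a small ample class to both $A$ and $B$ and approximating the metrics. Finally $A^3-3A^2B=\overline L^3-3AB^2$, and $AB^2=2gv\cdot v^{-2}\theta_{T^2}^2\ll v^{-1}\log D$.
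\end{proof}

\subsection{Orders of vanishing}

\begin{definition}
Fix weights $\alpha,\beta>0$. At $z=(x,x')$, choose local parameters $t_1$ at $x$ and $t_2$ at $x'$. The \emph{order} $\nu_z$ of a section or effective divisor is the least value of $i\alpha+j\beta$ over the monomials $t_1^it_2^j$ occurring in its local equation.
\end{definition}

\begin{lemma}\label{Vanishing}
Suppose $\alpha\ge\hh(x)+2\log D$ and $\beta\ge\hh(x')+2\log D$. If $0\ne\sigma\in\Gamma_k$ has norm at most $e^{bk}$, then
$$\nu_z(\sigma)/k\ge-h_L(z)-b-O(1+u+v).$$
\end{lemma}

\begin{proof}
Choose $(i,j)$ realizing $\nu_z(\sigma)$. Its Taylor coefficient $\gamma$ is a well-defined nonzero element of the fiber of $kL+i\,p_1^*\Omega+j\,p_2^*\Omega$ at $z$. Work over a number field over which $z$ is rational.

At a finite place, $x$ and $x'$ reduce to smooth points of the minimal regular model, whose dualizing sheaf is the pullback of that of $\CX$. The product of their residue discs maps into one residue class of the N\'eron model of $J\times J$. So $kL$ has a frame of constant norm on this open unit bidisc, and $\|\gamma\|\le1$.

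At an infinite place, use the bidisc $|t_1|,|t_2|\le1/D$ in uniformizing coordinates. A potential for $\overline L$ there is the quadratic form defining $h_L$, evaluated up to a constant factor on the integrals of orthonormal eigendifferentials. Each integral is $O(1/D)$, so the potential is $O(1+u+v)$. Cauchy's inequality gives
$$\log\|\gamma\|\le bk+2(i+j)\log D+O(k(1+u+v)).$$
The normalized sum of $-\log\|\gamma\|$ over all places is $kh_L(z)+i\hh(x)+j\hh(x')$, and the lemma follows.
\end{proof}

The next lemma is a variant of Vojta's form of Dyson's lemma \cite{Vo89}. We include a proof because our points may share coordinates.

\begin{lemma}\label{Dyson}
Let $E$ be an effective $\QQ$-divisor on $(X\times X)_{\overline\QQ}$ with $a_1=E\cdot(X\times\pt)>0$ and $a_2=E\cdot(\pt\times X)>0$. Let $Z$ be a set of $R$ points, with at most $R_1$ on any $\pt\times X$ and at most $R_2$ on any $X\times\pt$. Put $V=E^2+(2g+R)a_1^2$. Then
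$$\frac1R\sum_{z\in Z}\nu_z(E)\le\sqrt{\frac{V\alpha\beta}R}+\frac VR\Big(\frac{\alpha R_1}{a_2}+\frac{\beta R_2}{a_1}\Big).$$
\end{lemma}

\begin{proof}
Germs of curves without a common component satisfy $(C\cdot C')_z\ge\nu_z(C)\nu_z(C')/\alpha\beta$. For integral weights, substitute $t_1=s_1^\alpha$ and $t_2=s_2^\beta$ and use the usual inequality for multiplicities. The general case follows by scaling and continuity.

Let $C$ be irreducible and not a fiber, with local equation $F$, and put $c_2=C\cdot(X\times\pt)$. The expression $(\partial F/\partial t_2)\,dt_2$ defines a nonzero section of $\OO(C)\otimes p_2^*\Omega$ on $C$. Since $\nu_z(\partial F/\partial t_2)\ge\nu_z(C)-\beta$,
$$C^2+(2g-2)c_2\ge\sum_z\nu_z(C)\big(\nu_z(C)-\beta\big)/\alpha\beta.$$
Intersecting $C$ with $X\times\pt$ shows that $\nu_z(C)/\alpha\le c_2$. Thus $\sum_z\nu_z(C)^2/\alpha\beta\le C^2+(2g+R)c_2$.

Let $E_0$ be $E$ with its fiber components removed. Summing over all pairs of components of $E_0$ gives
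$$\sum_z\nu_z(E_0)^2/\alpha\beta\le E_0^2+(2g+R)a_1^2.$$
Let $\phi_1\le a_1$ and $\phi_2\le a_2$ be the total multiplicities in $E$ of the curves $\pt\times X$ and $X\times\pt$. Then $E_0^2=E^2-2\phi_1a_2-2\phi_2a_1+2\phi_1\phi_2\le E^2-\phi_1a_2-\phi_2a_1$. Therefore
$$\sum_z\nu_z(E_0)^2/\alpha\beta+\phi_1a_2+\phi_2a_1\le V.$$
Since $\sum\nu_z(E)\le\sum\nu_z(E_0)+\alpha R_1\phi_1+\beta R_2\phi_2$, the Cauchy-Schwarz inequality gives the result.
\end{proof}

\section{Points of Small Degree}

In this section $D$ is admissible and $K$ is an inert field with $|\Delta|\le D^{1/100}$. We keep the notation $h$, $Q$, $y$, $Y$ of Section 3.

\begin{theorem}\label{Main}
There are effective absolute constants $c>0$ and $D_*$ such that, if $D\ge D_*$, every $P\in X(\overline\QQ)$ of degree $n\le c\min(\log D,\#W/h)$ has $h_F(P)\le D^5$.
\end{theorem}

Suppose $P$ is a counterexample, with conjugates $P_1,\dots,P_n$, and put $\hh=\hh(P)$. Then $\hh>D^5$ by \eqref{KS}. By Theorem \ref{Flat}(2), uniformly in $f$ and $i$,
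\begin{equation}\label{flatP}
|(P_i)_f|^2=(1+o(1))\hh/g.
\end{equation}
Here and below $o(1)$ refers to $D\to\infty$, and is effective. The parameters $u,v,T$ chosen below are real. Every inequality has room to spare, so we replace them by nearby rational ones with $\|T\|\le1$ when applying Section 5.

\subsection{Pairs of conjugate points}

We first show that the conjugates of $P$ cannot cancel on the eigenspaces where $y$ lies.

\begin{lemma}\label{NoCancel}
Let $\pi=\sum_i(P_i-\xi)\in J(\QQ)\otimes\QQ$. Then $\sum_fY_f|\pi_f|^2\ge n\hh/3g$.
\end{lemma}

\begin{proof}
The left side is $\sum_{i,j}\langle P_i,YP_j\rangle$, and by \eqref{flatP} its diagonal terms total $(1+o(1))n\hh/g$. It suffices to prove that $\langle P_i,YP_j\rangle\ge-\hh/2gn$ for all $i,j$.

Suppose this fails at $z=(P_i,P_j)$. Put $u=1/8gn$ and $\overline L=\overline L(u,u,-Y)$, so that $h_L(z)\le-5u\hh$. Apply Lemma \ref{Vanishing} with $\alpha=\beta=2\hh$. Every section in $\Gamma_k$ of norm at most $e^{u\hh k}$ then has multiplicity at least $uk$ at $z$.

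By \eqref{geom} and Theorem \ref{SmallCM}, the class $L(u/2,u/2,-Y)$ has degree at least
$$(c_1+c_2)\Big(\frac1{8n}-O\Big(\frac1{\log D}\Big)\Big)\ge\frac{c_1+c_2}{16n}$$
on any irreducible curve, provided $c$ is small. So it is nef, and by \eqref{adj} it remains nef when $Y$ is slightly perturbed. Thus $L$ is numerically a nef class plus $gu(X\times\pt+\pt\times X)$. For $k$ large, $kL$ therefore stays globally generated after subtracting up to $uk$ copies of each fiber through $z$. Consequently, multiplicity at least $uk$ at $z$ imposes at least $u^2k^2/2$ independent conditions.

It follows that at least $u^2k^2/2$ of the successive minima of $\Gamma_k$ exceed $e^{u\hh k}$. We also need a lower bound for the others. By Zhang's inequality on successive minima \cite{Zh}, infinitely many $x$ have $|x|^2\le\theta^2/2g+1\ll\log D$. Pairs of such points are Zariski dense and have $h_L\ll\log D$. By the product formula, every nonzero section in $\Gamma_k$ has norm at least $e^{-O(k\log D)}$.

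Since $L$ is ample, \eqref{geom} shows that $\Gamma_k$ has rank at most $k^2$. Minkowski's second theorem and Lemma \ref{Siu} now give $u^3\hh\ll gn\log D$. That is, $\hh\ll g^4n^4\log D\ll D^4(\log D)^5$, a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{Main}}

Put $\alpha=2\hh$ and $\beta=\hh(Q)+2\log D$. The trivial bound $(L'/L)(1,\eta)\ll\sqrt{|\Delta|}\log^2|\Delta|$ and \eqref{CS} give $\beta\ll D^{1/100}$. Note also that $nh\le\#W=D^{o(1)}$.

Both $\pi$ and $y$ lie in $J(K)\otimes\QQ$. If $y_f\ne0$, then $\pi_f$ is a multiple of $y_f$ by Theorem \ref{GZK}. Lemma \ref{NoCancel} and Theorem \ref{SmallCM} therefore give
$$S:=\sum_f\langle\pi_f,y_f\rangle^2=\sum_f|\pi_f|^2|y_f|^2\gg\frac{nh\,\alpha\beta}g.$$
Define $T$ by $T_f=\langle\pi_f,y_f\rangle/\sqrt S$. Then $\|T\|=1$ and $\langle\pi,Ty_1\rangle=\langle\pi,Ty\rangle=\sqrt S$. Consider the set
$$Z=\{(wP_i,wQ^\sigma):w\in W,\ 1\le i\le n,\ \sigma\in\Gal(H/K)\}.$$
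The points $wQ^\sigma$ are distinct, so $Z$ has $R=nh\,\#W$ elements and we may take $R_2=n$. The stabilizer of a point in $W$ is cyclic, hence of order at most two, so we may take $R_1=2nh$.

The group $W$ preserves the height function $\hh(\cdot)$ and the pairing, and commutes with $T$. So the mean of $\langle x,Tx'\rangle$ over $(x,x')\in Z$ is $\sqrt S/nh$. This is at least
$$s:=c_0\sqrt{\frac{\alpha\beta}{g\,nh}}$$
for an absolute constant $c_0>0$.

Let $0<\delta<1$ be a constant to be chosen; implied constants will not depend on it. Put $u=s/4\alpha$, and choose $v$ so that $\overline L=\overline L(u,v,T)$ has
$$L^2=8(g^2uv-1)=\delta\,\#W/g.$$
Then $g^2uv\asymp1$, whence
\begin{equation}\label{sizes}
v\asymp\frac{s\,nh}{g\beta},\qquad v^2\asymp\frac{\alpha\,nh}{\beta g^3},\qquad u^2\asymp\frac\beta{\alpha g\,nh}.
\end{equation}
As $\alpha>D^5$, we have $u\le1\le\sqrt g\le v$ and $v=o(s)$.

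For $(x,x')\in Z$, \eqref{flatP} gives $u|x|^2\le s/4$. Theorem \ref{Flat}(2) gives $|x'|^2\ll\sqrt g\,\beta$, so $v|x'|^2=o(s)$. The mean of $h_L$ over $Z$ is therefore at most $-3s/2$.

By Riemann-Roch, $\Gamma_k$ has rank at least $L^2k^2/3$ for large $k$. Minkowski's first theorem and Lemma \ref{Siu} give a nonzero section of norm at most $e^{bk}$, where
$$b\ll\frac{v\log D}{L^2}\ll\frac{nh}{\delta\,\#W}\cdot\frac{\log D}\beta\cdot s\le\frac c\delta\,s.$$
We take $c$ so small in terms of $\delta$ that $b\le s/4$. Let $E$ be the divisor of this section, divided by $k$. Averaging Lemma \ref{Vanishing} over $Z$ gives
\begin{equation}\label{lower}
\frac1R\sum_{z\in Z}\nu_z(E)\ge s.
\end{equation}

Now apply Lemma \ref{Dyson}, with $a_1=2gu=gs/2\alpha$ and $a_2=2gv\asymp s\,nh/\beta$. By \eqref{sizes}, $(2g+R)a_1^2\ll g^2\beta/\alpha=o(1/g)$. Hence $V\le2L^2$ for large $D$, and
$$\frac VR\le\frac{2\delta}{g\,nh}\ll\frac{\delta s^2}{\alpha\beta}.$$
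The three terms in the bound of Lemma \ref{Dyson} are then $O(\sqrt\delta\,s)$, $O(\delta s)$ and $O(\delta sn/g)$. For a small enough absolute $\delta$, this contradicts \eqref{lower}. Choosing first $\delta$, then $c$, and then $D_*$ completes the proof. \qed

\subsection{Abelian surfaces and twists}

\begin{definition}
Let $\CD$ be the set of admissible $D\ge D_*$ such that $X^D$ has no CM point of degree two, and which have an inert field with $|\Delta|\le D^{1/100}$ and $12(\log D)^{1/3}\le c\min(\log D,2^{\omega(D)}/h)$.
\end{definition}

We shall use the isogeny theorem of Masser and W\"ustholz, in the effective form of \cite{GaRe}. If two abelian surfaces $A,A'$ are isogenous over a field of degree $n$, they are related in each direction by an isogeny of degree at most $(2n\max(1,h_F(A)))^{O(1)}$. We enlarge $D_*$ if necessary.

\begin{corollary}\label{DensityOne}
The set $\CD$ has density one among the discriminants. Let $D\in\CD$, and let $F$ be a number field of degree at most $(\log D)^{1/3}$. Then $h_F(P)\le D^5$ for every $P\in X^D(F)$. Moreover every abelian surface $A_{/F}$ with $\End(A_{\overline F})\otimes\QQ\cong B_D$ has stable Faltings height at most $2D^5$.
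\end{corollary}

\begin{proof}
Almost all $D\le x$ have $2^{\omega(D)}\ge(\log x)^{\log2-\varepsilon}$. By Theorem \ref{SmallField} and $h\ll\sqrt{|\Delta|}\log|\Delta|$, almost all have a suitably small inert field with $h\le(\log x)^{(\log2)/2+\varepsilon}$. The required inequality follows since $(\log2)/2>1/3$. A CM point of degree two belongs to an order of class number at most two. There are finitely many such orders, and each embeds into $B_D$ only for a set of $D$ of density zero. So $\CD$ has density one, and the bound for $P$ is Theorem \ref{Main}.

The Galois group of $F$ acts on $B_D$ through a finite subgroup of $B_D^\times/\QQ^\times$, which is cyclic or dihedral of order at most $12$. Over the corresponding extension, $A$ is isogenous to a surface with an action of $\OO$. That surface has height at most $D^5$ by Theorem \ref{Main}. By the isogeny theorem, the two heights differ by $O(\log D)$.
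\end{proof}

\begin{corollary}\label{Twists}
Let $D\in\CD$, let $N$ and $d$ be squarefree with $(N,D)=1$, and let $m\mid DN$. If $C^D(N,d,m)$ has a rational point, then its image on $X^D$ has Faltings height at most $D^5$. Moreover $\log|d|\ll D^5$ and $N\le D^{O(1)}$.
\end{corollary}

\begin{proof}
A rational point of the twist gives a point of $X^D_0(N)$ over $\QQ(\sqrt d)$. Let $P$ be its image on $X^D$, so that $h_F(P)\le D^5$. As $X^D(\RR)$ is empty, $\QQ(P)=\QQ(\sqrt d)$. Theorem \ref{Flat}(3) then bounds $d$.

Over an extension of bounded degree, the point is represented by an $\OO$-linear isogeny $\phi:A\to A'$ with kernel $(\ZZ/N\ZZ)^2$. Since $P$ is not a CM point, $\End(A)=\OO$. Thus $\Hom(A,A')=\phi\,\mathfrak a$ for a two-sided fractional ideal $\mathfrak a\supset\OO$, equal to $\OO$ away from $N$. At $\ell\mid N$ this ideal is generated by a power of $\ell$, and $\phi$ does not kill $A[\ell]$. So $\mathfrak a=\OO$, and every isogeny $A\to A'$ has degree at least $N^2$. The isogeny theorem bounds $N$.
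\end{proof}

We close with a family in which rational points do exist.

\begin{example}
Let $D$ be a product of $2r$ distinct primes which are $1\bmod12$ and inert in $K=\QQ(\sqrt{-7})$. Here $h=1$. The points with CM by the maximal order of $K$ are defined over $K$, and complex conjugation acts on them as $w_D$ \cite[\S5]{GoRo}. So $X^D/w_D$ has at least $2^{2r-1}$ rational points, and no local or descent obstruction can apply to it. Once $r$ exceeds an effective absolute constant, Theorem \ref{Main} applies with $n=2$. Every rational point of $X^D/w_D$ then lifts to a point of Faltings height at most $D^5$.
\end{example}

\end{document}
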